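\documentclass[11pt, oneside]{amsart}
\usepackage{amsmath, amsfonts, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}
\newtheorem{construction}[thm]{Construction}

\newcommand{\integers}{\mathbb Z}
\newcommand{\dist}{\textup{\textsf{d}}}
\newcommand{\energy}{\mathcal E}

\begin{document}

\title{The Threshold for Cubulating Small Cancellation Free Products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We cubulate those quotients of free products of cubulated groups in which three consecutive pieces always make up less than half of a relator. This includes the $C'(\frac16)$ quotients, and we prove that $\frac16$ is optimal. We construct infinite hyperbolic groups with property~(T) satisfying the classical $C'(\lambda)$ condition for each $\lambda>\frac16$, and others satisfying $C(p)$ for each $p$.
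\end{abstract}

\maketitle

\section{Introduction}

Jankiewicz and Wise proved that a $C'_*(\frac1{20})$ quotient of a free product of cubulated groups is cubulated \cite{JW}. The best known constant is $\frac16$, due to Martin and Steenbock \cite{MS}, whose theorem extends that of Wise for free groups \cite{Wise} and has a relative version \cite{EN}. In this paper we weaken the hypothesis further, and we find the exact constant. We first cubulate under a strict form of Wise's $B(6)$ condition, which allows a piece to be nearly half of a relator. We then show that for each $\lambda>\frac16$, every nontrivial free product of finitely generated groups, other than $\integers_2*\integers_2$, has an infinite $C'_*(\lambda)$ quotient with property~(T). It also has such a $C_*(p)$ quotient for each $p$. Thus $C'_*(\lambda)$ guarantees a cubulation if and only if $\lambda\le\frac16$, and no $C_*(p)$ condition does.

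The negative result applies equally to ordinary presentations. There $C'(\lambda)$ imposes no restriction on the group when $\lambda>\frac15$ \cite{Gol}, so the range at issue is $\frac16<\lambda\le\frac15$. The problem of cubulating $C(p)$ groups goes back to \cite{Wise}. Munro and Petyt found a $C(6)$ group that has no cocompact cubulation, although it is virtually special, and they record as open whether some $C(p)$ condition suffices \cite{MP}. Our examples show that none does. Infinite groups with property~(T) were known in graphical small-cancellation theory \cite{Gromov, OW}, and Oppenheim recently located the threshold for property~(T) in random groups \cite{Opp}.

Section~\ref{sec:background} sets up small cancellation over free products. Section~\ref{sec:convexity} proves convexity and Helly properties, and Section~\ref{sec:walls} applies them to the walls of Wise and Martin--Steenbock. Section~\ref{sec:RV} uses a construction of Rozenman and Vadhan to find a small set of long words whose collapse to short words forces property~(T). Section~\ref{sec:shorten} brings about this collapse with small-cancellation relators, by means of a diagram of slowly shrinking hexagons. Our main result is Theorem~\ref{thm:main}, proven in Section~\ref{sec:main}. Section~\ref{sec:examples} gives the classical examples, and describes one borderline case that we leave open.

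\section{Background on small cancellation over free products}\label{sec:background}

\subsection{Pieces}
Let $F=G_1*\cdots*G_r$, where $r\ge2$ and the factors are nontrivial. Let $T$ be the tree with a \emph{central vertex} for each $g\in F$, a \emph{factor vertex} for each coset $gG_i$, and an edge of length $\frac12$ joining $g$ to $gG_i$. The group $F$ acts freely on edges and on central vertices. Let $o$ be the central vertex $1$, so that $|g|=\dist(o,go)$ is the syllable length of $g$.

A \emph{presentation over $F$} is $G=\langle G_1,\ldots,G_r\mid R_1,\ldots,R_s\rangle$, where $s$ is finite and no $R_j$ is conjugate into a factor. A \emph{relator} is any conjugate $R$ of some $R_j^{\pm1}$. We write $A_R$ for its axis in $T$ and $\|R\|$ for its translation length.

\begin{defn}\label{defn:conditions}
A \emph{piece} in $R$ is a vertex of $A_R$, or a finite edge-path in $A_R\cap A_{R'}$ for a relator $R'\ne R^{\pm1}$. The presentation satisfies:
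\begin{itemize}
\item $C'_*(\lambda)$ if each piece in each $R$ has length $<\lambda\|R\|$;
\item $C_*(p)$ if each subpath of $A_R$ that is a concatenation of fewer than $p$ pieces has length $<\|R\|$;
\item $B'_*(6)$ if each subpath of $A_R$ that is a concatenation of at most three pieces has length $<\frac12\|R\|$.
\end{itemize}
\end{defn}

We have $C'_*(\frac16)\Rightarrow B'_*(6)\Rightarrow C_*(7)$ and $C'_*(\frac15)\Rightarrow C_*(6)$. If $F$ is instead a free group with Cayley tree $T$, the same definitions give the classical conditions $C'(\lambda)$ and $C(p)$.

\begin{rem}\label{rem:syllables}
In \cite{LS, MS, JW} a piece is a word, and its syllables are counted. A piece of ours through $m$ factor vertices has length at most $m$, and yields such a word with $m$ syllables. Hence their $C'_*(\lambda)$ condition implies ours. Conversely, such a word with $m$ syllables yields a piece of length $m-1$. Our metric examples will satisfy $|P|+1<\lambda\|R\|$ for each piece $P$, so they are $C'_*(\lambda)$ in both senses.
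\end{rem}

\subsection{The polygonal complex}
Let $N$ be the kernel of $F\to G$. The following is standard under the metric hypothesis, and we give the usual argument in the generality that we need.

\begin{lem}\label{lem:embed}
If the presentation is $C_*(6)$ then each $G_i$ embeds in $G$. Hence $N$ acts freely on $T$.
\end{lem}
\begin{proof}
Form a space $Z$ by joining a classifying space of each $G_i$ to a common vertex by an edge $e_i$. Then $T$ is obtained from $\widetilde Z$ by collapsing the lifts of the classifying spaces. If the lemma fails, there is a map to $Z$ from a disc with holes, sending the outer boundary to an essential loop in a classifying space, and sending the boundary of each hole to a loop that follows the axis of a relator for one period. Choose it with the fewest holes, and transverse to the midpoints of the $e_i$. The preimage of these midpoints consists of circles and of arcs joining holes. Regard the holes and arcs as the vertices and edges of a planar graph, and take a component whose bounded faces contain no holes.

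The boundary of each bounded face lifts to a closed path in $\widetilde Z$. There is no monogon, since axes do not backtrack, and along a bigon two axes share two consecutive edges. Merge arcs that cobound bigons. Each bounded face now has at least three sides, and each edge corresponds to a common subpath of two axes. If the edge joins distinct holes then this subpath is a piece, as otherwise the two holes would cancel. So if there are no loops then every vertex has valence at least $6$. If there are loops, pass to an innermost loop together with all that it encloses. In both cases we obtain a connected planar graph with $v$ vertices, $e$ edges and $f$ bounded faces, where $2e\ge6v-5$ and $2e\ge3f$. This contradicts $v-e+f=1$.
\end{proof}

Assume $C_*(6)$. Let $X$ be obtained from the graph $X^1=N\backslash T$ by attaching one \emph{polygon} along $\langle R\rangle\backslash A_R$ for each $N$-orbit of axes. Then $X$ is simply connected and $G$ acts on it cocompactly. The action on edges is free, so each edge lies in boundedly many polygons. The factor vertices are stabilized by the conjugates of the $G_i$. We continue to use the word piece for the image of a piece, so that a path lying in two distinct polygons is a piece. As $X$ is a simply connected $C(6)$ complex, its polygons embed and it is contractible \cite{Gersten, MW, Wise}.

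\subsection{Disc diagrams}
Let $D\to X$ be a disc diagram of minimal area for its boundary path. Its interior arcs are pieces. A \emph{spur} is a vertex of valence one. A \emph{shell} is a 2-cell $Q$ whose boundary consists of an \emph{outer path}, which is a subpath of the boundary path of $D$, followed by $i(Q)\le3$ interior arcs. We use Greendlinger's lemma in the form given in \cite[Thm~V.4.3]{LS}.

\begin{thm}\label{thm:greendlinger}
If $D$ has no spur, and is neither a single vertex nor a single 2-cell, then $\sum(4-i(Q))\ge6$, where the sum is over the shells of $D$.
\end{thm}

A 2-cell of $D$ is \emph{flat} if its boundary consists of exactly six interior arcs.

\begin{lem}\label{lem:standard}
Suppose the presentation is $C_*(6)$.
\begin{enumerate}
\item If the $G_i$ are torsion-free and no relator is a proper power, then $G$ is torsion-free.
\item Suppose there is $K$ such that in every minimal area diagram, each 2-cell is joined to a non-flat 2-cell by crossing at most $K$ edges. Then $G$ is hyperbolic relative to $\{G_i\}$. This applies under $C_*(7)$.
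\end{enumerate}
\end{lem}
\begin{proof}
(1) The stabilizer of $A_R$ is $\langle R\rangle$, so polygons have trivial stabilizers. A finite subgroup therefore acts freely on the contractible 2-complex $X$, and is trivial.

(2) Consider a nonsingular diagram with $n$ boundary edges, and suppress its interior vertices of valence two. If $Q$ then has $d(Q)$ sides, Euler's formula gives $\sum(d(Q)-6)\le n$. At most $n$ of the 2-cells have a boundary edge, so at most $8n$ are not flat. Perimeters are bounded, so $X$ satisfies a linear isoperimetric inequality and $X^1$ is hyperbolic. As each edge lies in finitely many polygons, it also lies in only finitely many embedded cycles of each length. Thus $X^1$ is a fine hyperbolic graph, and the action of $G$ satisfies Bowditch's definition \cite{Bow}.
\end{proof}

For a free group $F$, the complex $X$ is the Cayley complex, and the conclusion of (2) is that $G$ is hyperbolic.

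\section{Convexity}\label{sec:convexity}

In this section and the next we assume $B'_*(6)$.

\begin{defn}
A nonempty connected subcomplex $Y\subset X$ is \emph{2-convex} if, for each polygon $Q\not\subset Y$, each immersed path in $\partial Q\cap Y$ is a concatenation of at most two pieces.
\end{defn}

\begin{lem}\label{lem:convex}
A 2-convex subcomplex $Y$ contains every geodesic of $X^1$ whose endpoints lie in $Y$.
\end{lem}
\begin{proof}
Otherwise there is a geodesic $\gamma$ with no edge in $Y$ that joins distinct vertices of $Y$. Choose a path $\sigma$ in $Y$ and a diagram $D$ between $\gamma$ and $\sigma$, minimizing first the area and then the number of edges. Then $D$ has no spur. No 2-cell with an edge on $\sigma$ maps into $Y$, since we could push $\sigma$ across it. So a subpath of $\sigma$ running along a 2-cell is a concatenation of at most two pieces.

By $B'_*(6)$, no polygon is bounded by a geodesic together with at most three pieces. Hence $D$ is not a single 2-cell, and no shell has its outer path in $\gamma$. By $C_*(7)$, no shell has its outer path in $\sigma$. So each shell contains an endpoint of $\gamma$ in the interior of its outer path. By Theorem~\ref{thm:greendlinger} there are exactly two shells, each containing one endpoint, and one of them has $i(Q)\le1$. This shell is bounded by a subpath of $\gamma$ and at most three pieces, which is impossible.
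\end{proof}

It follows that a nonempty intersection of 2-convex subcomplexes is connected, and so 2-convex. Each polygon is 2-convex. In particular, two distinct polygons are disjoint or meet in a single piece.

\begin{lem}\label{lem:helly}
Finitely many pairwise intersecting 2-convex subcomplexes have a common vertex.
\end{lem}
\begin{proof}
By induction it suffices to treat three subcomplexes $Y_1,Y_2,Y_3$. Choose a diagram $D$ with boundary path $\sigma_1\sigma_2\sigma_3$, where $\sigma_i$ lies in $Y_i$, minimizing the area and then the number of edges. We are done if some $\sigma_i$ is trivial, so suppose that none is. As above, $D$ has no spur, and a subpath of $\sigma_i$ along a 2-cell is a concatenation of at most two pieces. By $C_*(7)$, the diagram is not a single 2-cell. If a shell $Q$ contains $j$ of the three corners in the interior of its outer path, then $2(j+1)+i(Q)\ge7$. So $j\ge1$ and $4-i(Q)\le2j-1$. The sum over all shells is therefore at most $5$, contradicting Theorem~\ref{thm:greendlinger}.
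\end{proof}

\begin{defn}
A \emph{gallery} is a sequence of polygons $Q_1,\ldots,Q_m$ with $Q_i\ne Q_{i+1}$, together with points $p_0,\ldots,p_m$, such that $p_{i-1},p_i\in\partial Q_i$ and no concatenation of at most three pieces in $\partial Q_i$ contains both $p_{i-1}$ and $p_i$.
\end{defn}

\begin{lem}\label{lem:gallery}
In a gallery, $Q_i\cap Q_j=\emptyset$ when $|i-j|\ge2$, and $p_0\notin Q_j$ when $j\ge2$. The union $Y_m=Q_1\cup\cdots\cup Q_m$ is 2-convex.
\end{lem}
\begin{proof}
We have $p_0\notin Q_2$, since $Q_1\cap Q_2$ is a piece containing $p_1$. We prove the rest by induction on $m$. As $Y_{m-1}$ is 2-convex, $Q_m\cap Y_{m-1}$ is connected. It contains $p_{m-1}\in Q_{m-1}$. If it met $Y_{m-2}$, it would therefore meet $Y_{m-2}\cap Q_{m-1}=Q_{m-2}\cap Q_{m-1}$. Two pieces of $Q_{m-1}$ would then connect $p_{m-2}$ to $p_{m-1}$. Hence $Q_m\cap Y_{m-2}=\emptyset$.

Let $S$ be a path in $\partial Q\cap Y_m$, where $Q$ is not one of the $Q_i$. If $S$ meets both $Q_{i-1}$ and $Q_{i+1}$, then a subpath of $S$ joins them within $Q_i$, and so three pieces connect $p_{i-1}$ to $p_i$. Hence $S$ lies in a union of two pieces $Q\cap Q_i$ and $Q\cap Q_{i+1}$.
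\end{proof}

\section{The wallspace}\label{sec:walls}

The following blow-up, and the use of subdivision to balance its walls, are due to Martin and Steenbock \cite{MS}. See also \cite{JW}.

\begin{construction}\label{construction:blowup}
Let $G_i$ act on a CAT(0) cube complex $C_i$ with base vertex $o_i$. After subdividing $C_i$, distances in $G_io_i$ are even and each involution fixes a vertex. For each pair $\{g,h\}\subset G_i$ choose a combinatorial geodesic between $go_i$ and $ho_i$. This can be done equivariantly. Indeed, if an involution $t$ exchanges $g$ and $h$, then it fixes the median $m$ of $go_i$, $ho_i$ and a $t$-fixed vertex, and we use $[go_i,m]\cup t[go_i,m]$.

In $X^1$, replace each factor vertex $v=gG_i$ by a \emph{fibre} $E_v=gC_i$, attaching the edge from the central vertex $g$ at $go_i$. For a central vertex let $E_v=\{v\}$. Using the chosen geodesics, the boundary of each polygon $Q$ lifts to a cycle $\widehat Q$. Let $M$ bound the number of fibre edges in any $\widehat Q$. Subdivide each edge of $X^1$ into $q$ edges, where $q>M$ is odd, and attach a 2-cell along each $\widehat Q$. The result is a simply connected $G$-complex $E$ with a projection to $X$. We give the edges of $E$ length one. Each $\widehat Q$ has even length.
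\end{construction}

A \emph{node} is either an edge of $E$ outside the fibres, or the set of edges dual to a hyperplane of a fibre. Its \emph{location} is the point of $X^1$ to which the midpoints of its edges project. Each $\widehat Q$ contains at most one edge of each node. Two nodes are \emph{antipodal in $Q$} if they contain antipodal edges of $\widehat Q$. This generates an equivalence relation, and a \emph{wall} is the set of edges in an equivalence class. We say $Q$ is a \emph{polygon of} the wall $W$ if $\widehat Q$ has an edge in $W$.

Each square and each $\widehat Q$ has an even number of edges in $W$. Since $E$ is simply connected, $W$ partitions the vertices into two halfspaces, and $W$ is exactly the set of edges that join them. Let $C$ be the dual CAT(0) cube complex \cite{Sageev, CN, HW}. There is an equivariant map $E^0\to C^0$, and the distance between the images of two vertices is the number of walls that separate them.

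\begin{lem}\label{lem:chain}
Let $\nu_0,\ldots,\nu_m$ be nodes such that $\nu_{i-1},\nu_i$ are antipodal in $Q_i$ and $Q_i\ne Q_{i+1}$. Then the $Q_i$ and the locations of the $\nu_i$ form a gallery. Consequently, distinct nodes of a wall have distinct locations.
\end{lem}
\begin{proof}
Each arc of $\partial Q$ between the locations of antipodal nodes has length at least $\frac12|\partial Q|-\frac M{2q}>\frac12|\partial Q|-\frac12$. Three pieces have total length at most $\frac12|\partial Q|-\frac12$, since $|\partial Q|$ is an integer and edges have length $\frac12$. This proves the first claim. A shortest chain between two nodes of a wall has $Q_i\ne Q_{i+1}$, so the second follows from Lemma~\ref{lem:gallery}.
\end{proof}

We call these the \emph{galleries of} the wall. By taking shortest chains, we see that any two distinct polygons of a wall are the first and last polygons of one of its galleries.

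\begin{lem}\label{lem:separation}
There is $c>0$ such that any two central vertices $u,u'$ are separated by at least $c\,\dist_E(u,u')$ walls.
\end{lem}
\begin{proof}
Let $\gamma$ be a geodesic of $X^1$ from $u$ to $u'$, and lift it to a path $\widehat\gamma$ that is geodesic in each fibre. An edge of $\widehat\gamma$ is \emph{good} if its wall contains no other edge of $\widehat\gamma$, in which case that wall separates $u$ from $u'$. If $e$ is not good, then a gallery $Q_1,\ldots,Q_m$ of its wall leads from $e$ to another edge $e'$ of $\widehat\gamma$. By Lemmas~\ref{lem:convex} and~\ref{lem:gallery}, the subpath of $\gamma$ between their locations lies in this gallery.

Suppose first that $e$ lies in a fibre $E_v$. As $v\notin Q_j$ for $j\ge2$, the polygon $Q_1$ contains an edge of $\gamma$ at $v$. Moreover $\widehat Q_1$ crosses the hyperplane dual to $e$. There are boundedly many such polygons, so in each fibre all but boundedly many edges of $\widehat\gamma$ are good.

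Call an edge $f$ of $\gamma$ good if the middle edge $e$ of its subdivision is good. Suppose $f$ is not good, and that $e'$ comes after $e$. Let $\bar f$ be the edge opposite to $f$ in $\partial Q_1$. Since $q>M$, the antipode of $e$ lies in $\bar f$. A geodesic cannot contain both $f$ and $\bar f$, so $m\ge2$. The piece $Q_1\cap Q_2$ contains $\bar f$ but not $f$, and $\gamma$ runs along $Q_1$ from $f$ until it meets this piece. Let $b$ be the terminal vertex of the path $\gamma\cap Q_1$, and let $[f,b]$ be its subpath starting with $f$. We conclude that
\begin{equation}\label{eq:spoil}
\text{the arc of $\partial Q_1$ from $b$ forwards through $\bar f$ is a piece.}
\end{equation}
In particular, $[f,b]$ is not a concatenation of at most two pieces. The symmetric statements hold if $e'$ comes before $e$.

Thus each edge of $\gamma$ that is not good lies in a path $\rho=[a,b]=\gamma\cap Q$ that is not a concatenation of at most two pieces. We claim that every such $\rho$ contains a good edge. For an edge $f$ of $\rho$, with opposite edge $\bar f$ in $\partial Q$, consider the following conditions:
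\begin{itemize}
\item[(E1)] the arc of $\partial Q$ from $b$ forwards through $\bar f$ is a piece;
\item[(E2)] $[a,f]$ is a piece;
\item[(L1)] the arc of $\partial Q$ from $a$ backwards through $\bar f$ is a piece;
\item[(L2)] $[f,b]$ is a piece.
\end{itemize}
If $f$ is not good then one of them holds. Indeed, suppose $e'$ comes after $e$. If $Q_1=Q$ then (E1) is \eqref{eq:spoil}. If $Q_1\ne Q$, then the part of $\gamma\cap Q_1$ starting with $f$ is not a piece, so it extends beyond $b$, and (L2) holds. The other direction gives (L1) or (E2).

The first edge of $\rho$ satisfies neither (L1) nor (L2), and the last satisfies neither (E1) nor (E2). So if no edge of $\rho$ is good, there is an edge $f$ satisfying (E1) or (E2) whose successor $f'$ satisfies (L1) or (L2). If (E2) and (L2) hold, then $\rho$ is a concatenation of two pieces. If (E1) and (L1) hold, then so is the complement of $\rho$ in $\partial Q$, which has length at least $\frac12|\partial Q|$. If (E1) and (L2) hold, then so is the arc from $f'$ through $\bar f$, which has length $\frac12|\partial Q|$. The remaining case is symmetric. Each case is impossible, and the claim follows.

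Hence every edge of $\gamma$ is within a bounded distance of a good one. So for uniform constants $c_1,\kappa>0$, the number of good edges of $\widehat\gamma$ is at least $c_1|\gamma|$, and is also at least the number of its fibre edges minus $\kappa|\gamma|$. These two bounds give the lemma.
\end{proof}

\begin{lem}\label{lem:cocompact}
If each $G_i$ acts properly and cocompactly on $C_i$, then $G$ acts cocompactly on $C$.
\end{lem}
\begin{proof}
For a wall $W$, let $\widehat Y(W)\subset E$ be the union of its edges, the carriers of its hyperplanes, and the cycles $\widehat Q$ for the polygons $Q$ of $W$. It is connected, and its vertices are uniformly close to edges of $W$.

Crossing walls $W,W'$ have a common polygon, or contain crossing hyperplanes of a fibre. For otherwise $\widehat Y(W)$ has no edge in $W'$, and so lies in one halfspace of $W'$, and vice versa. The two opposite halfspaces are then disjoint, since a path from their intersection to $\widehat Y(W)$ could have no first edge in $W\cup W'$.

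Let $\mathcal V$ be a finite family of at least two pairwise crossing walls. For $W\in\mathcal V$ let $Y(W)\subset X$ be the union of its polygons and the locations of its hyperplanes. This is either a vertex or a connected union of polygons, and we check that it is 2-convex. Let $Q\not\subset Y(W)$, and let $S$ be an arc in $\partial Q\cap Y(W)$ of length at most $\frac12|\partial Q|$. By Lemma~\ref{lem:convex} applied to $Q$, the arc $S$ is a geodesic. Its endpoints lie in a gallery of $W$, so $S$ does as well, and hence it is a concatenation of at most two pieces. In particular $|S|<\frac12|\partial Q|$, so there are no longer arcs to consider.

By Lemma~\ref{lem:helly}, the subcomplexes $Y(W)$ have a common vertex $v$. The sets $\Sigma(W)=\widehat Y(W)\cap E_v$ intersect pairwise. Indeed, $Y(W)\cap Y(W')$ is connected. If it contains an edge at $v$, then the point where that edge is attached to $E_v$ lies in both sets. Otherwise it equals $\{v\}$, and $W,W'$ contain crossing hyperplanes of $E_v$.

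Each $\Sigma(W)$ lies in the $2M$-neighborhood of a convex subcomplex of $E_v$ contained in $\Sigma(W)$. If $W$ has a hyperplane in $E_v$, we take its carrier. By Lemma~\ref{lem:gallery}, applied to a gallery starting at this hyperplane, $\widehat Q$ crosses it for each polygon $Q\ni v$ of $W$. If $W$ has no hyperplane in $E_v$, we take any vertex of $\Sigma(W)$. In this case any two polygons of $W$ containing $v$ are consecutive in a gallery, so their intersection contains a point other than $v$. They therefore share an edge at $v$, and $\Sigma(W)$ has diameter at most $2M$.

Adding to a convex subcomplex all the cubes that meet it preserves convexity. Doing this $2M$ times gives a convex subcomplex that contains $\Sigma(W)$ and lies in its $(2M\dim E_v)$-neighborhood. By the Helly property of CAT(0) cube complexes, these have a common vertex. So all walls of $\mathcal V$ pass uniformly close to one vertex of $E$. Since $E$ is locally finite and $G$-cocompact, there are finitely many orbits of such families $\mathcal V$. Thus $C$ is finite dimensional, and it has finitely many orbits of maximal cubes, since these correspond to the maximal families of pairwise crossing walls.
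\end{proof}

\section{Construction of Rozenman and Vadhan}\label{sec:RV}

A \emph{list} $S=(g_1,\ldots,g_m)$ of elements of $F$ may have repetitions. It is \emph{symmetric} if each element occurs as often as its inverse. Given an affine isometric action of $F$ on a real Hilbert space, let
$$\energy(S)=\inf_\xi\ \frac1m\sum_{i=1}^m\|g_i\xi-\xi\|^2 .$$
The lists below arise from the derandomized squaring of Rozenman and Vadhan \cite{RV}, which was applied to representations of finite groups in \cite{CMR}. We give a version for affine actions. What matters is that the number of entries is only polynomial in their length.

\begin{lem}\label{lem:squaring}
Let $d=8^{12}$, and let $S_0$ be a symmetric list whose size is a perfect square. There are symmetric lists $S_n$ of size $d^n|S_0|$, whose entries are products of $2^n$ entries of $S_0$, such that $\energy(S_n)\ge(\frac32)^n\energy(S_0)$ for every action.
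\end{lem}
\begin{proof}
For each perfect square $m$, the Margulis--Gabber--Galil graph is an $8$-regular graph with $m$ vertices whose nontrivial eigenvalues have absolute value at most $5\sqrt2$ \cite[Thm~8.2]{HLW}. The twelfth power $(a_{ij})$ of its adjacency matrix is symmetric with row sums $d$, and its nontrivial eigenvalues are at most $d/4$. Given $S_n=(g_1,\ldots,g_m)$, let $S_{n+1}$ contain $g_i^{-1}g_j$ with multiplicity $a_{ij}$. It is symmetric, and its size $dm$ is again a square.

Fix $\xi$, and let $\eta$ be the mean of the vectors $g_i\xi$. The eigenvalue bound gives
$$\frac1{dm}\sum_{i,j}a_{ij}\|g_i^{-1}g_j\xi-\xi\|^2=\frac1{dm}\sum_{i,j}a_{ij}\|g_j\xi-g_i\xi\|^2\ \ge\ \frac32\cdot\frac1m\sum_i\|g_i\xi-\eta\|^2 .$$
Let $\zeta=\frac12(\xi+\eta)$. Since $g\zeta-\zeta=\frac12(g\xi-\eta)+\frac12(g\eta-\xi)$, we have
$$\|g\zeta-\zeta\|^2\le\tfrac12\|g\xi-\eta\|^2+\tfrac12\|g^{-1}\xi-\eta\|^2 .$$
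Averaging over the symmetric list $S_n$ shows that $\energy(S_n)\le\frac1m\sum\|g_i\xi-\eta\|^2$. Hence $\energy(S_{n+1})\ge\frac32\energy(S_n)$.
\end{proof}

The next step, which plays the growth of displacement against short relations, follows an idea of Gromov and Silberman \cite{Gromov, Sil}.

\begin{cor}\label{cor:T}
Suppose $S_0$ generates $F$. Let $G$ be a quotient of $F$ in which each entry of $S_n$ equals a product of at most $\ell$ entries of $S_0$. If $|S_0|\ell^2<(\frac32)^n$ then $G$ has property~\textup{(T)}.
\end{cor}
\begin{proof}
For any affine isometric action of $G$, the triangle inequality gives $\energy(S_n)\le|S_0|\ell^2\energy(S_0)$. So $\energy(S_0)=0$ by Lemma~\ref{lem:squaring}. But by Shalom's theorem \cite[Thm~6.1]{Shalom}, a finitely generated group without property~(T) has an affine isometric action on a Hilbert space with no almost fixed points, and for this action $\energy(S_0)>0$.
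\end{proof}

\section{Shortening words}\label{sec:shorten}

In this section $F$ is either a free product other than $\integers_2*\integers_2$, or a free group of rank $r\ge2$ acting on its Cayley tree. A \emph{letter} is a nontrivial element of a factor in the first case, and a generator or its inverse in the second. Fix letters $x$ and $y\ne z$ such that every word $xt_1xt_2\cdots xt_k$ with $t_i\in\{y,z\}$ is in normal form. We can take them from three different factors, or take $y,z$ in a factor of order at least three. In a free group we take two generators $x,y$ and let $z=y^{-1}$.

\subsection{Generic words}
\begin{lem}\label{lem:generic}
Let $\mathcal U\subset F$ be finite, and prescribe finitely many positive even lengths. Let $\Lambda$ be the sum of these lengths and of all $|U|$ with $U\in\mathcal U$. Suppose $2^m>2\Lambda^2$ and let $\mu=4m+1$. Then there are words $w_j$ in $x,y,z$ of the prescribed lengths such that the segments $\sigma_j=[o,w_jo]$ satisfy:
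\begin{enumerate}
\item $g\sigma_j\cap\sigma_k$ has length $<\mu$, unless $j=k$ and $g=1$;
\item $g\sigma_j\cap[o,Uo]$ has length $<\mu$, for all $g\in F$ and $U\in\mathcal U$.
\end{enumerate}
\end{lem}
\begin{proof}
Cut the $w_j$ consecutively from one word $xt_1xt_2\cdots$, where the $t_i\in\{y,z\}$ are independent and uniform. If (1) or (2) fails, then a subword of some $w_j$ with $4m$ letters has a second occurrence, in some $w_k^{\pm1}$ or $U^{\pm1}$. There are at most $2\Lambda^2$ pairs of positions for the two occurrences. For each pair, the coincidence forces at least $m$ of the $t_i$ to take values determined by $U$ or by earlier letters. For an occurrence in $w_k^{-1}$, which might overlap the first, one uses the second half of the later subword. So each pair has probability at most $2^{-m}$, and with positive probability there is no coincidence.
\end{proof}

Suppose that each $|w_j|\ge20\mu$. We will use defining relators $R=u_1\cdots u_k$ and $R=U^{-1}u_1\cdots u_k$, where $U\in\mathcal U$, $k\ge1$, and the $u_i$ are words $w_j^{\pm1}$ with distinct indices. This factorization determines a bi-infinite $R$-invariant path in $T$, which is a concatenation of translates of the $\sigma_j$ and of $[o,Uo]$. We call it the \emph{track} of $R$, and we use its translates as the tracks of the conjugates of $R^{\pm1}$. A segment $g\sigma_j$ in this concatenation is a \emph{side} of \emph{type} $j$. Its \emph{core} is obtained by deleting a segment of length $2\mu$ from each end. A path \emph{uses} a side if it contains a segment of length $3\mu$ of the core.

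\begin{lem}\label{lem:track}
For relators of this form:
\begin{enumerate}
\item $R$ is hyperbolic, and $A_R$ is an alternating concatenation of the cores and of \emph{gaps}. A gap has length at most $4\mu$, or at most $4\mu+|U|$ where $U$ occurs.
\item If $A_{R'}$ uses a side of $R$, then this is also a side of $R'$.
\item If $A_R$ and $hA_R$ both use a side of $R$, then $h\in\langle R\rangle$. In particular, $\langle R\rangle$ is the stabilizer of $A_R$.
\end{enumerate}
Hence if a piece in $A_R\cap A_{R'}$ uses a side of type $j$, then $R$ and $R'$ come from distinct defining relators, and both involve $w_j$.
\end{lem}
\begin{proof}
Let $\sigma,\sigma'$ be consecutive sides, and let $\tau$ be the part of the track between them. The two sides are distinct even when $k=1$, since $R\neq1$ by Lemma~\ref{lem:generic}(2). By Lemma~\ref{lem:generic}, the tree $\tau\cup\sigma'$ meets $\sigma$ in a terminal segment of length $<2\mu$. Likewise $\sigma\cup\tau$ meets $\sigma'$ in an initial segment of length $<2\mu$. So the geodesic from the end of the first core to the start of the second is nontrivial and meets these cores only at its endpoints. The cores and these geodesics form a line translated by $R$, which proves (1).

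A segment of $A_{R'}$ of length $3\mu$ is covered by two sides of $R'$ and at most one translate of some $[o,Uo]$. One of the three contains a subsegment of length $\mu$, so (2) follows from Lemma~\ref{lem:generic}. Finally, the sides of $R$ of a given type form a single $\langle R\rangle$-orbit, and sides have trivial stabilizers. So (3) follows from (2).
\end{proof}

\subsection{A diagram of hexagons}
\begin{construction}\label{construction:hexagons}
We build discs $D_1\subset D_2\subset\cdots$ tiled by hexagons, with a common boundary vertex $b$. Let $\omega_k$ be the boundary path of $D_k$ from $b$ to $b$. It will be the concatenation of the \emph{outer arcs} of the hexagons in \emph{layer} $k$, and each outer arc will have at least two edges. The disc $D_1$ is a single hexagon, whose outer arc is all of $\omega_1$.

Given $D_k$, attach a new edge, called a \emph{rung}, at each vertex in the interior of an outer arc. These vertices cut $\omega_k$ into subpaths. Each subpath has either one edge, or two edges that belong to different hexagons. Along each subpath attach a hexagon of layer $k+1$, bounded by the subpath, the rungs at its ends, and a new outer arc. The first and last subpaths have only one rung, as there is none at $b$. Each new outer arc has two, three, or four edges. This defines $D_{k+1}$.

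Observe that two hexagons share at most one edge. Let $h_k$ be the number of hexagons in layer $k$, and let $n_k$ be the number of edges of $\omega_k$. Then $h_{k+1}=n_k-h_k+1$ and $n_{k+1}=6h_{k+1}-n_k-2(h_{k+1}-1)$. Since $h_1=1$ and $n_1=6$, we obtain
$$h_k=2k^2-k,\qquad n_k=4k^2+2k .$$
An edge has \emph{level} $k$ if it first appears in $D_k$. The edges of a hexagon in layer $k$ have level $k-1$ or $k$.
\end{construction}

The number of edges of $\omega_k$ grows only quadratically. We will let their lengths decay exponentially, but so slowly that each hexagon is almost regular.

\begin{lem}\label{lem:shorten}
Fix $\lambda>\frac16$, $p\ge7$ and $B\ge2$. There is $c$ such that the following holds for all large $n$. Let $\mathcal U\subset F$ consist of at most $B^n$ elements, each of length at most $B^n$. Then there is a $C'_*(\lambda)$ presentation, and also a $C_*(p)$ presentation, whose group $G$ has these properties:
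\begin{enumerate}
\item each $U\in\mathcal U$ is equal in $G$ to a product of at most $cn^4$ letters from $\{x,y,z\}^{\pm1}$;
\item $G$ is infinite and hyperbolic relative to the factors, and no relator is a proper power.
\end{enumerate}
\end{lem}
\begin{proof}
We may assume that $\lambda\le\frac15$, so that both presentations will be $C_*(6)$, and that $|\mathcal U|>r$. Let $m=n^2$ and $\mu=4n^2+1$. In both constructions the total length $\Lambda$ will be $2^{O(n)}$, so Lemma~\ref{lem:generic} applies when $n$ is large.

\emph{The $C_*(p)$ presentation.} For each $U$ take a word $w_U$ of length $20p\mu$ and the relator $U^{-1}w_U$. Then (1) holds. By Lemma~\ref{lem:track} no piece uses a side, so each piece meets the cores in total length less than $6\mu$. A subpath of $A_R$ of length $\|R\|$ meets the cores in total length $(20p-4)\mu$. Hence $C_*(p)$ holds, and Lemma~\ref{lem:standard} gives relative hyperbolicity.

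\emph{The $C'_*(\lambda)$ presentation.} Choose an integer $a\ge11$ with $1+\frac8a<\lambda(6-\frac{12}a)$. This is where we need $\lambda>\frac16$. Let $K$ be the least integer with $(1+\frac1a)^K\ge B^n$, so that $K=O(n)$, and set
$$\ell_k=2\left\lceil a\mu\,(1+\tfrac1a)^{K-k}\right\rceil\qquad(0\le k\le K).$$
Then $\ell_0\ge B^n$ and $2a\mu\le\ell_k\le\ell_{k-1}\le(1+\frac1a)\ell_k+2$.

Take a copy of $D_K$ for each $U\in\mathcal U$, and orient its edges. Label each edge of level $k$ in each copy by its own word $w_j$ of length $\ell_k$. The hexagon $D_1$ contributes the relator $U^{-1}w$, where $w$ is the label of $\omega_1$. Every other hexagon contributes its boundary label. The paths $\omega_k$ and $\omega_{k+1}$ differ by the hexagons of layer $k+1$, so $U$ is equal in $G$ to the label of $\omega_K$. This label has $(4K^2+2K)\cdot2a\mu=O(n^4)$ letters, and (1) holds.

Let $P\subset A_R\cap A_{R'}$ be a piece, where $R$ comes from a hexagon $H$ in layer $k$ and $R'$ comes from a hexagon $H'$. We claim that
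$$|P|\le\ell_{k-1}+10\mu .$$
If $P$ uses no side of $R$, then $|P|$ is at most $6\mu$ plus the length of a gap. The claim follows, since $U$ occurs only when $k=1$, and $|U|\le\ell_0$. Suppose instead that $P$ uses a side of $R$ of type $j$. By Lemma~\ref{lem:track}, the hexagons $H$ and $H'$ are distinct and share the edge labeled $w_j$. They share no other edge, so every side of $R$ or $R'$ used by $P$ has type $j$. Consecutive sides have different types, so $P$ uses at most one side of each relator. At least one of $H,H'$ is not in the first layer, and all gaps in the corresponding axis have length at most $4\mu$. Measuring along that axis gives $|P|\le(|w_j|-4\mu)+2(4\mu+3\mu)$, which proves the claim.

Using $\mu\le\ell_k/2a$, we obtain
$$|P|+1\le(1+\tfrac1a)\ell_k+13\mu\le(1+\tfrac8a)\ell_k\quad\text{and}\quad\|R\|\ge6(\ell_k-4\mu)\ge(6-\tfrac{12}a)\ell_k .$$
Thus $|P|+1<\lambda\|R\|$.

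For relative hyperbolicity, consider a flat 2-cell in a minimal area diagram, coming from a hexagon in layer $k$. Each of its cores has length at least $18\mu$, so each side is used by one of its six pieces. Apply this to a side in the outer arc. The 2-cell across that piece comes from another hexagon containing the same edge. Hence $k<K$, and this neighbor comes from layer $k+1$. We therefore reach a non-flat 2-cell within $K$ steps, and Lemma~\ref{lem:standard} applies.

\emph{The group is infinite.} In both presentations, Lemma~\ref{lem:track} shows that no relator is a proper power, that $G$ acts freely on the polygons of $X$, and that the $s$ defining relators give distinct orbits. If $G$ were finite then $X$ would have $r|G|$ edges and $s|G|$ polygons. As $s>r$, this gives $\chi(X)>1$, whereas $X$ is contractible.
\end{proof}

\section{Main theorem}\label{sec:main}

An action is \emph{proper} if each ball contains $gv$ for only finitely many $g$, where $v$ is a base vertex. A group is \emph{cubulated} if it acts properly and cocompactly on a CAT(0) cube complex.

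\begin{thm}\label{thm:main}
Let $F=G_1*\cdots*G_r$, where $r\ge2$ and the factors are nontrivial.
\begin{enumerate}
\item Let $G=\langle G_1,\ldots,G_r\mid R_1,\ldots,R_s\rangle$ be a $B'_*(6)$ presentation. If each $G_i$ acts properly $[$and cocompactly$]$ on a CAT(0) cube complex, then so does $G$. The action is free when the $G_i$ are torsion-free and no relator is a proper power.
\item Suppose the $G_i$ are finitely generated and $F\not\cong\integers_2*\integers_2$. For each $\lambda>\frac16$ there is a $C'_*(\lambda)$ presentation over $F$ whose group is infinite, is hyperbolic relative to $\{G_i\}$, and has property~\textup{(T)}. For each $p$ there is a $C_*(p)$ presentation with the same properties.
\end{enumerate}
\end{thm}
\begin{proof}
(1) Let $C$ be the dual cube complex of Section~\ref{sec:walls}, and let $o$ also denote the image of the base vertex in $E$. If $\dist_E(o,go)\le n$, then $g$ is a product of at most $n$ elements, each of which lies in some $G_i$ and moves $o_i$ by at most $n$. There are finitely many such $g$, so $G$ acts properly on $C$ by Lemma~\ref{lem:separation}. Lemma~\ref{lem:cocompact} gives cocompactness. A proper action of a torsion-free group is free, so the last statement follows from Lemma~\ref{lem:standard}.

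(2) Choose a symmetric generating list $S_0$ of letters that includes $x,y,z$, and add copies of $1$ until its size is a square. Let $S_n$ be as in Lemma~\ref{lem:squaring}, and let $B=d|S_0|$. The list $S_n$ has at most $B^n$ entries, each of length at most $2^n$. Choose $n$ large enough that Lemma~\ref{lem:shorten} applies to these entries and $|S_0|(cn^4)^2<(\frac32)^n$. Both resulting groups have property~(T) by Corollary~\ref{cor:T}.
\end{proof}

\begin{cor}
Let $F\not\cong\integers_2*\integers_2$ be a free product of $r\geq 2$ nontrivial cubulated groups. Every $C'_*(\lambda)$ quotient of $F$ is cubulated if and only if $\lambda\le\frac16$. There is no $p$ for which every $C_*(p)$ quotient of $F$ is cubulated.
\end{cor}
\begin{proof}
Every action of a group with property~(T) on a CAT(0) cube complex has bounded orbits \cite{NR}. So the groups in Theorem~\ref{thm:main}(2) have no proper action.
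\end{proof}

\begin{rem}
Theorem~\ref{thm:main}(1) also holds if proper is taken to mean only that stabilizers are finite. By Lemma~\ref{lem:separation}, a subgroup fixing a vertex of $C$ has bounded orbits in the fine hyperbolic graph $X^1$. Such a subgroup of a relatively hyperbolic group is finite or fixes a factor vertex $v$; see \cite{Bow}. In the latter case it has bounded orbits in $E_v$ by Lemma~\ref{lem:chain}, so it fixes a point of $E_v$ and is again finite.
\end{rem}

\section{Small cancellation groups that are not cubulated}\label{sec:examples}

\begin{exmp}
For each $\lambda>\frac16$ there is a group $G$ with the following properties:
\begin{enumerate}
\item $G$ has a finite presentation on two generators that satisfies the classical $C'(\lambda)$ condition.
\item $G$ is infinite, torsion-free and hyperbolic, and has property~(T).
\end{enumerate}
For each $p$ there is such a group with $C(p)$ in place of $C'(\lambda)$.

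Indeed, Lemma~\ref{lem:shorten} applies to the free group of rank two acting on its Cayley tree, and the proof of Theorem~\ref{thm:main}(2) goes through unchanged. Torsion-freeness follows as in Lemma~\ref{lem:standard}. So the constant $\frac16$ in Wise's theorem \cite{Wise} is also optimal.
\end{exmp}

We close by examining the condition $B'_*(6)$ from both sides.

\begin{exmp}
For each $\lambda<\frac12$ there are $B'_*(6)$ presentations that are not $C'_*(\lambda)$. Use Lemma~\ref{lem:generic} to choose words with $|w_0|=\ell$ and $|w_1|=|w_2|=\ell+60\mu$, where $\ell$ is large and $\mu=O(\log\ell)$. Take the relators $w_0w_1$ and $w_0w_2$. By Lemma~\ref{lem:track}, pieces use only sides of type $0$. Hence three consecutive pieces have total length at most $\ell+22\mu$, while $\frac12\|R\|\ge\ell+26\mu$. On the other hand, the core of $\sigma_0$ is a piece of length $\ell-4\mu$, and $\|R\|\le2\ell+60\mu$.
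\end{exmp}

\begin{exmp}
The inequality in $B'_*(6)$ must be strict for the cocompact statement. Let $F=\langle a\mid a^3\rangle*\langle b\mid b^3\rangle$, with the single defining relator $R=(ab)^3$. Then $\|R\|=6$ and pieces have length at most $1$, so three pieces never exceed half of $R$. The quotient is a planar crystallographic group with a rotation of order three. It is not cubulated, by Hagen's theorem that the point group of a cubulated $n$-dimensional crystallographic group is conjugate into the symmetry group of the $n$-cube \cite{Hagen}.

This group does act properly on a cubulated $\mathbb R^3$. We do not know whether the non-strict inequality suffices for a proper action for arbitrary cubulated factors.
\end{exmp}

\begin{thebibliography}{HLW06}

\bibitem[Bow12]{Bow} B.~H. Bowditch. Relatively hyperbolic groups. \emph{Internat. J. Algebra Comput.}, 22, 2012.

\bibitem[CMR13]{CMR} S.~Chen, C.~Moore, and A.~Russell. Small-bias sets for nonabelian groups: derandomizing the Alon--Roichman theorem. arXiv:1304.5010.

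\bibitem[CN05]{CN} I.~Chatterji and G.~Niblo. From wall spaces to CAT(0) cube complexes. \emph{Internat. J. Algebra Comput.}, 15, 2005.

\bibitem[EN21]{EN} E.~Einstein and T.~Ng. Relative cubulation of small cancellation free products. arXiv:2111.03008.

\bibitem[Ger87]{Gersten} S.~M. Gersten. Reducible diagrams and equations over groups. In \emph{Essays in group theory}. Springer, 1987.

\bibitem[Gol78]{Gol} A.~I. Gol'berg. On the impossibility of strengthening certain results of Greendlinger and Lyndon. \emph{Uspekhi Mat. Nauk}, 33, 1978.

\bibitem[Gro03]{Gromov} M.~Gromov. Random walk in random groups. \emph{Geom. Funct. Anal.}, 13, 2003.

\bibitem[Hag14]{Hagen} M.~F. Hagen. Cocompactly cubulated crystallographic groups. \emph{J. Lond. Math. Soc.}, 90, 2014.

\bibitem[HLW06]{HLW} S.~Hoory, N.~Linial, and A.~Wigderson. Expander graphs and their applications. \emph{Bull. Amer. Math. Soc.}, 43, 2006.

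\bibitem[HW14]{HW} G.~C. Hruska and D.~T. Wise. Finiteness properties of cubulated groups. \emph{Compos. Math.}, 150, 2014.

\bibitem[JW21]{JW} K.~Jankiewicz and D.~T. Wise. Cubulating small cancellation free products. arXiv:2111.03948.

\bibitem[LS77]{LS} R.~C. Lyndon and P.~E. Schupp. \emph{Combinatorial group theory}. Springer, 1977.

\bibitem[MP24]{MP} Z.~Munro and H.~Petyt. Coarse obstructions to cocompact cubulation. arXiv:2407.09275.

\bibitem[MS17]{MS} A.~Martin and M.~Steenbock. A combination theorem for cubulation in small cancellation theory over free products. \emph{Ann. Inst. Fourier}, 67, 2017.

\bibitem[MW02]{MW} J.~P. McCammond and D.~T. Wise. Fans and ladders in small cancellation theory. \emph{Proc. London Math. Soc.}, 84, 2002.

\bibitem[NR98]{NR} G.~A. Niblo and M.~A. Roller. Groups acting on cubes and Kazhdan's property (T). \emph{Proc. Amer. Math. Soc.}, 126, 1998.

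\bibitem[Opp26]{Opp} I.~Oppenheim. The property (T) threshold for random groups and Banach fixed point properties. arXiv:2609.21255.

\bibitem[OW07]{OW} Y.~Ollivier and D.~T. Wise. Kazhdan groups with infinite outer automorphism group. \emph{Trans. Amer. Math. Soc.}, 359, 2007.

\bibitem[RV05]{RV} E.~Rozenman and S.~Vadhan. Derandomized squaring of graphs. In \emph{APPROX--RANDOM 2005}. Springer, 2005.

\bibitem[Sag95]{Sageev} M.~Sageev. Ends of group pairs and non-positively curved cube complexes. \emph{Proc. London Math. Soc.}, 71, 1995.

\bibitem[Sha00]{Shalom} Y.~Shalom. Rigidity of commensurators and irreducible lattices. \emph{Invent. Math.}, 141, 2000.

\bibitem[Sil03]{Sil} L.~Silberman. Addendum to ``Random walk in random groups'' by M.~Gromov. \emph{Geom. Funct. Anal.}, 13, 2003.

\bibitem[Wis04]{Wise} D.~T. Wise. Cubulating small cancellation groups. \emph{Geom. Funct. Anal.}, 14, 2004.

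\end{thebibliography}

\end{document}
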